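\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathtools,tikz-cd}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\Kb}{\mathsf{K}^b}
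\newcommand{\perm}{\mathsf{perm}}
\newcommand{\Pm}{\mathsf{P}}
\newcommand{\DAM}{\mathsf{DAM}_{\mathsf{gm}}}
\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}

\title{The Tensor-Triangular Geometry of Artin--Tate Cobordism Motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Balmer spectrum of compact Artin--Tate modules over the algebraic cobordism spectrum $\MGL$, over an arbitrary field and with only the exponential characteristic inverted. The spectrum maps onto the homogeneous spectrum of the Lazard ring. A fibre of characteristic zero is a point. A fibre of characteristic $p$ consists of a spectrum of Artin motives, one \'etale point and, over the unoriented cobordism ring, one more point for each ordering of the field. The Artin points together form the spectrum of permutation modules over the Lazard ring, and we describe how the other points are attached to it. This classifies the thick tensor ideals. No vanishing conjecture is assumed.
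\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For many purposes, two objects of a tensor-triangulated category are interchangeable once each can be built from the other by cones, retracts and tensor products. The classification of objects up to this relation is encoded in a single space, the Balmer spectrum \cite{Bal05}. For finite spectra the classification is due to Hopkins--Smith \cite{HS}, and it rests on complex cobordism. For compact motivic spectra it is not known over any field.

Between motivic spectra and Voevodsky motives lie the modules over algebraic cobordism, the universal oriented theory. Let $k$ be a field of exponential characteristic $e$, and write $M(E)$ for the free $\MGL[1/e]$-module on $\Spec(E)$. We call
\[\cK(k)\coloneqq\mathsf{thick}\big(M(E)(n)\mid E/k\text{ finite separable},\ n\in\Z\big)\subseteq\Mod_{\MGL[1/e]}(\SH(k))\]
the category of \emph{Artin--Tate cobordism motives}. It sees both the Galois theory of $k$ and the geometry of formal group laws. This paper answers the following question:
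\begin{center}
\emph{How do these two kinds of information combine in $\Spc(\cK(k))$?}
\end{center}

The corresponding question for Voevodsky motives has been answered in stages. Peter \cite{Peter} treated rational coefficients under a vanishing hypothesis. Gallauer \cite{Gal19} treated Tate motives over algebraically closed fields. Balmer--Gallauer treated Artin--Tate motives over real closed fields \cite{BG22} and Artin motives over all fields \cite{BG25a,BG25b}. The closest work to ours is that of Schemeil--Sparks \cite{SS}. They compute the spectrum of Artin--Tate motives with $\F_p$-coefficients over every field of characteristic different from $p$, and the integral Tate spectrum under a hypothesis on its rational part.

On the homotopical side, Joachimi \cite{Joa}, Heller--Ormsby \cite{HO} and Du--Vishik \cite{DV} produce thick ideals and primes of motivic spectra. Burklund--Hahn--Senger \cite{BHS} describe $2$-complete real Artin--Tate spectra as a deformation of $C_2$-spectra. As far as we know, the spectrum of $\cK(k)$ has not been computed before.

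\subsection{The points}
Let $L=\Z[1/e][x_1,x_2,\dots]$, with $x_n$ of degree $n$, be the Lazard ring with $e$ inverted. It acts on $\cK(k)$, so there is a comparison map
\[\varpi:\Spc(\cK(k))\longrightarrow\Spec^h(L).\]
For a homogeneous prime $\p$, let $\kappa(\p)$ be the degree zero part of its graded residue field. The \emph{characteristic} of $\p$ is that of $\kappa(\p)$. Let $I_\infty\subseteq L$ be the ideal generated by the coefficients of the $2$-series. If $e\neq2$, then $L/I_\infty$ is the unoriented cobordism ring $\pi_*\MO$ \cite{Qui}.

Let $\Gamma_k$ be the absolute Galois group of $k$. The Chow weight structure gives a tt-functor
\[t:\cK(k)\longrightarrow\cA(k)\coloneqq\Kb(\perm(\Gamma_k;L)^\natural)\]
to bounded complexes of summands of graded permutation modules over $L$.

\begin{theoremA}
For every field $k$, the set $\Spc(\cK(k))$ is the disjoint union of the following subspaces.
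\begin{enumerate}
\item A subspace $V$, onto which $\Spc(t)$ maps $\Spc(\cA(k))$ homeomorphically. Its fibre over $\p$ is the spectrum $\Spc(\DAM(k;\kappa(\p)))$ of Artin motives with coefficients in $\kappa(\p)$.
\item For each prime $p\neq e$, a subspace $W_p$ which $\varpi$ maps homeomorphically onto $\Spec^h(L/p)$.
\item An open subspace $U\cong\Sper(k)\times\Spec^h(L/I_\infty)$, on which $\varpi$ is the second projection.
\end{enumerate}
\end{theoremA}

Here $\Sper(k)$ is the space of orderings of $k$. The fibres of $V$ are known by \cite{BG25a,BG25b}; in characteristic zero they are singletons.

Let us outline the proof. At a prime $p$ we cut the spectrum using the cones of $\rho=\{-1\}$ and of a Bott map $\tau$, and we show that $t$ detects nilpotence on the closed piece. For motives, this partition and this use of a weight complex functor are due to Schemeil--Sparks \cite{SS}. There the closed piece is identified by means of a retraction onto Artin motives. We have no such retraction, because the cobordism of a field has higher homotopy groups in weight zero. Instead we lift powers of the twisted cohomology classes of Balmer--Gallauer to self-maps of one fixed object, in the manner of the periodicity theorem of \cite{HS}. This makes $\Spc(t)$ injective, and a descent argument then shows that it is an embedding. In characteristic zero we use Kimura's finite-dimensionality of curves to reduce to the prime field.

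\subsection{The topology}
Write $\et(\p)$ for the point of $W_p$ over $\p$, and $r_\alpha(\p)$ for the point $(\alpha,\p)$ of $U$. Base change to a separable closure $k^s$ gives a point $a(\p)\in V$ over each $\p$.

Let $k_\alpha$ be the real closure at an ordering $\alpha$, and let $\p$ have characteristic $2$. The space $\Spc(\DAM(k_\alpha;\kappa(\p)))$ has a generic point and two closed points \cite{BG22,BG25a}. One of the closed points maps to $a(\p)$. We write $a_\alpha(\p)\in V$ for the image of the other, and $b_\alpha(\p)\in V$ for the image of the generic point.

\begin{theoremB}
For each prime $p\neq e$, the part $V_p$ of $V$ lying over $\Spec^h(L/p)$ is closed. The closures of the remaining points are as follows, where $\q$ runs over the homogeneous primes containing $\p$.
\begin{enumerate}
\item If $\p$ has characteristic zero, the closure of $a(\p)$ consists of the points $a(\q)$ and, for $\q$ of positive characteristic, $\et(\q)$.
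\item The closure of $\et(\p)$ consists of the points $\et(\q)$ and $a(\q)$.
\item The closure of $r_\alpha(\p)$ consists of the points $r_\alpha(\q)$, $\et(\q)$, $b_\alpha(\q)$, $a_\alpha(\q)$ and $a(\q)$.
\end{enumerate}
A subset $Z$ is closed if and only if it is specialisation closed, it meets $U$ and each $V_p$ and $W_p$ in a relatively closed subset, and $\varpi(Z)$ is proconstructible.
\end{theoremB}

For example, if $k$ is real closed and $\p\supseteq I_\infty$, the fibre over $\p$ is the following space, with specialisations pointing upwards.
\[\begin{tikzcd}[sep=small]
a_\alpha(\p) && a(\p) & \\
& b_\alpha(\p) \arrow[ul,no head] \arrow[ur,no head] && \et(\p) \arrow[ul,no head]\\
&& r_\alpha(\p) \arrow[ul,no head] \arrow[ur,no head] &
\end{tikzcd}\]

Each ordering $\alpha$ gives a real realisation $\mathrm{Re}_\alpha$ from $\cK(k)$ to perfect $\MO$-modules. In terms of objects, our classification reads as follows.

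\begin{corollaryC}
An object $X\in\cK(k)$ lies in the thick tensor ideal $\langle Y\rangle$ if and only if:
\begin{enumerate}
\item $t(X)\in\langle t(Y)\rangle$;
\item for each $p\neq e$, the support of the $L$-module $\pi_{*,*}(X_{k^s}/p)[\tau^{-1}]$ is contained in that of $\pi_{*,*}(Y_{k^s}/p)[\tau^{-1}]$;
\item for each $\alpha$, the support of $\pi_*\mathrm{Re}_\alpha(X)$ is contained in that of $\pi_*\mathrm{Re}_\alpha(Y)$.
\end{enumerate}
\end{corollaryC}

\section{Preliminaries}
\subsection{The spectrum of a tt-category}
Our tt-categories are the compact parts of rigidly-compactly generated stable symmetric monoidal $\infty$-categories. The support of $X$ is the set of primes not containing $X$, and $U(X)$ is its complement. We have $X\in\langle Y\rangle$ if and only if $\supp(X)\subseteq\supp(Y)$, and $\cP\rightsquigarrow\cQ$ if and only if $\cQ\subseteq\cP$ \cite{Bal05}.

A graded ring of twisted endomorphisms of the unit has a comparison map, which sends $\cP$ to the ideal generated by the homogeneous $f$ with $\cone(f)\notin\cP$. Localising the category at a homogeneous prime $\fP$ retains exactly the points whose image is contained in $\fP$ \cite{Bal10,DS14}. We shall also use the following facts, in which $F$ is a tt-functor.
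\begin{enumerate}
\item[(T1)] Fix $X$. If $F(f)=0$ implies $f^{\otimes n}\otimes\id_X=0$ for some $n$, then the image of $\Spc(F)$ contains $\supp(X)$ (\cite[Theorem~1.3]{Bal18}, \cite[Corollary~7.8]{BG22}).
\item[(T2)] If the right adjoint $F_*$ preserves compact objects, then the image of $\Spc(F)$ is $\supp(F_*\unit)$ \cite[Theorem~1.7]{Bal18}.
\item[(T3)] If $A$ is a compact separable commutative algebra of finite degree, then $\supp(A)$ is the coequaliser of $\Spc(\Mod_{A\otimes A}^\omega)\rightrightarrows\Spc(\Mod_A^\omega)$ \cite[Section~3]{Bal16}.
\item[(T4)] $\Spc$ turns filtered colimits into limits \cite{Gal18}. By compactness of the constructible topology, a point which lifts to every stage lifts to the limit.
\item[(T5)] A subset of a spectral space is closed if and only if it is proconstructible and specialisation closed. Hence an injective spectral map which reflects specialisations is an embedding.
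\end{enumerate}

The next lemma is a variant of Sanders' theorem that faithful functors induce spectral quotient maps \cite{San}.

\begin{lemma}\label{lem:descent}
Let $B$ be a commutative algebra in a big tt-category $\cT$, and let $\varphi:\Spc(\Mod_B^\omega)\to\Spc(\cT^\omega)$ be induced by $B\otimes-$. Suppose that $C\in\cT^\omega$ lies in the thick tensor ideal of $\cT$ generated by $B$. Then $\varphi^{-1}(\supp C)\to\supp(C)$ is surjective. If it is injective, it is a homeomorphism.
\end{lemma}
\begin{proof}
Let $\xi:\fib(\unit\to B)\to\unit$. The objects on which some $\xi^{\otimes n}$ vanishes form a thick tensor ideal containing $B$, and hence $C$. A morphism to $\unit$ which is killed by $B\otimes-$ factors through $\xi$. Surjectivity follows by duality and (T1).

Suppose that the map is injective. It is then a homeomorphism for the constructible topologies. Let $Y$ be a compact $B$-module, and let $Z$ be the constructible set $\varphi(\supp Y)\cap\supp(C)$. By (T5) it suffices to show that $Z$ is specialisation closed.

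If it is not, there are primes $\cQ\subseteq\cP$ with $\cP\in Z$ and $\cQ\notin Z$. Constructible sets are stable under unions and intersections of chains of primes. By Zorn's lemma we may therefore assume that no prime lies strictly between $\cQ$ and $\cP$. Then
\[\{\cP,\cQ\}=\bigcap\big(\supp(b)\cap U(s)\big),\qquad b\in\langle C\rangle\setminus\cP,\ s\in\cQ.\]
Choose $a\in\cP\setminus\cQ$. The constructible sets $Z$ and $U(a)$ agree on $\{\cP,\cQ\}$, so by compactness they agree on some $\supp(b)\cap U(s)$. Pass to the finite localisation which kills $s$. Now $\supp(B\otimes b)$ is the disjoint union of the supports of $Y\otimes b$ and $B\otimes a\otimes b$.

Let $e_a\to\unit\to f_a$ be the idempotent triangle of $\langle a\rangle$. The module $B\otimes b\otimes f_a$ lies in the localising ideal generated by $Y\otimes b$. For any $X$, the module $B\otimes X\otimes e_a$ lies in the one generated by $B\otimes a$. Since $(Y\otimes b)^\vee\otimes a=0$, there are no nonzero maps from the first module to the second. By adjunction, $\Hom(b\otimes f_a,X'\otimes e_a)=0$ for all $X'$ in the thick tensor ideal generated by $B$.

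Taking $X'=b[1]$ shows that $b\otimes f_a$ is a summand of $b$, and so is compact. Its support $\supp(b)\setminus\supp(a)$ is thus closed. It contains $\cP$ but not $\cQ$, a contradiction.
\end{proof}

\subsection{Cobordism motives}
Put $R=\MGL[1/e]$ and $H=\mathrm{H}\Z[1/e]$. We write $\otimes$ for the tensor product of $R$-modules, $\unit$ for its unit, and $\wedge$ for the smash product. Set
\[\pi_{i,j}X=\Hom(\unit(j)[i],X),\qquad X\{n\}=X(n)[2n].\]
The \emph{Chow degree} of $(i,j)$ is $i-2j$.

\begin{theorem}[Hopkins--Morel, Hoyois \cite{Hoy}]\label{thm:HMH}
The orientation $R\to H$, a map of $\mathbb{E}_\infty$-rings, induces an equivalence $R/(x_1,x_2,\dots)\simeq H$. There is a multiplicative slice spectral sequence from $L\otimes\pi_{*,*}H$ converging to $\pi_{*,*}R$, and likewise with finite coefficients.
\end{theorem}

Over any field $k$, the spectral sequence gives the following.
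\begin{enumerate}
\item[(R1)] $\pi_{i,j}R=0$ if $i<2j$ or $i<j$, and $\pi_{2*,*}R=L$.
\item[(R2)] $\pi_{-1,-1}R=k^\times[1/e]$, and multiplication by $x_1$ identifies this group with $\pi_{1,0}R$.
\end{enumerate}
Let $\rho:\unit(-1)[-1]\to\unit$ be the class of $-1$. It is killed by $2$.

\begin{lemma}\label{lem:devissage}
Let $X$ be an $R$-module. Assume that $\pi_{i,j}X=0$ for $i-j\ll0$, as holds for $X\in\cK(k)$, or that $\pi_{i,j}X=0$ for $i\ll0$. Fix $(i,j)$. If $\pi_{i-2q,j-q}(H\otimes X)=0$ for all $q\geq0$, then $\pi_{i,j}X=0$.
\end{lemma}
\begin{proof}
For $q\geq0$, put $N_n^q=\pi_{i-2q,j-q}(X/(x_1,\dots,x_n))$. These quotients are built from the $X\{m\}$ with $m\geq0$. Hence there is a $q_0$ such that $N_n^q=0$ for all $n$ and all $q>q_0$. There are exact sequences
\[N_{n-1}^{q+n}\longrightarrow N_{n-1}^q\longrightarrow N_n^q.\]
For $n\geq q_0$ they show that $N_n^q$ injects into the colimit over $n$, which is zero by assumption. If $N_n^q=0$ for all $q$, then $N_{n-1}^q=0$ by descending induction on $q$. Hence $N_0^0=0$.
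\end{proof}

By continuity of $\SH$, the functor $\cK(-)$ preserves filtered colimits of fields. For $E/k$ finite separable, $M(E)$ is a self-dual separable algebra of finite degree, and its category of compact modules is $\cK(E)$. From (T2) and (T4) we obtain:

\begin{lemma}\label{lem:image}
Let $k'/k$ be separable algebraic. The image of $\Spc(\cK(k'))$ in $\Spc(\cK(k))$ is the closed subset $\bigcap_E\supp(M(E))$, where $E$ runs over the finite subextensions.
\end{lemma}

Finally, let $F$ be a field containing a primitive $p^{th}$ root of unity. By the norm residue theorem \cite{Voe11}, its mod $p$ motivic cohomology is $(K^M_*(F)/p)[\tau]$, and inverting $\tau$ gives Galois cohomology. By induction over triangles, for $X\in\cK(F)$ we get
\begin{equation}\label{eq:BL}
\pi_{i,j}\big(H/p[\tau^{-1}]\otimes X\big)\cong H^{-i}(\Gamma_F,X_{\et}),
\end{equation}
where $X_{\et}$ is the \'etale realisation of the motive $H/p\otimes X$; see also \cite[Section~3.2]{SS}.

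\subsection{The weight complex functor}
Let $\cT(k)$ be the localising subcategory generated by $\cK(k)$. Let $\mathcal H$ consist of the summands of finite sums of objects $M(E)\{n\}$. By (R1) there are no positive extensions within $\mathcal H$, so it is the heart of a bounded weight structure on $\cK(k)$ \cite{Bon}. Transfers are $L$-linear and send $1$ to the degree. Hence (R1) also identifies $\mathcal H$ with the tensor category $\perm(\Gamma_k;L)^\natural$.

The objects of $\mathcal H$ generate a $t$-structure on $\cT(k)$, the Artin--Tate form of the Chow $t$-structure of \cite{BKWX}. An object $X$ lies in $\cT(k)_{\leq m}$ if and only if all the groups $\pi_{*,*}(M(E)\otimes X)$ vanish in Chow degrees above $m$, and similarly for $\cT(k)_{\geq m}$. Connective objects are closed under $\otimes$. Since $\mathcal H$ is closed under duals, tensoring with an object of $\mathcal H$ is $t$-exact.

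Write
\[R_{>m}\longrightarrow\unit\longrightarrow R_m\]
for the truncation triangles of the unit. Each $R_m$ is a commutative algebra, and $R_m\to R_{m-1}$ is a square-zero extension \cite[Section~7.4.1]{Lur}. The mapping spectra between the $R_0$-modules $R_0\otimes h$, for $h\in\mathcal H$, are discrete. So the compact $R_0$-modules form the category $\Kb(\mathcal H)=\cA(k)$, and the weight complex functor is
\[t=R_0\otimes-:\cK(k)\longrightarrow\cA(k).\]
It commutes with base change. For connective $X$, the map $X\to R_0\otimes X$ is an isomorphism on $0$-truncations. Hence $t$ is conservative, and each object $X$ in the heart of the $t$-structure is a retract of $R_0\otimes X$.

\subsection{Permutation modules}
For a profinite group $G$ and a field $\kappa$, write $\Pm(G;\kappa)=\Kb(\perm(G;\kappa)^\natural)$, so that $\Pm(\Gamma_k;\kappa)\simeq\DAM(k;\kappa)$. Its spectrum is a point if $\kappa$ has characteristic zero.

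Suppose that $G$ is finite and $\kappa$ has characteristic $p$. For a normal $p$-subgroup $N$ there is a modular fixed points functor $\Psi^N:\Pm(G;\kappa)\to\Pm(G/N;\kappa)$. These tt-functors are transitive in $N$, and $\Psi^N$ is a retraction of inflation \cite{BG25a}.

For a normal subgroup $N$ of index $p$, with $\sigma$ generating $G/N$, consider the chain complex of the corresponding $2$-dimensional representation sphere:
\begin{equation}\label{eq:sphere}
\Z[G/N]\xrightarrow{\,1-\sigma\,}\Z[G/N]\longrightarrow\Z.
\end{equation}
It is $\otimes$-invertible. Over $\kappa$ it is the object $u_N$ of \cite{BG25a} if $p$ is odd, and $u_N^{\otimes2}$ if $p=2$. The \emph{twisted cohomology} $H^{\bullet\bullet}(G;\kappa)$ is the multigraded ring of morphisms from $\unit$ to shifted tensor products of the $u_N$. It equals $\kappa\otimes_{\F_p}H^{\bullet\bullet}(G;\F_p)$.

\begin{theorem}[Balmer--Gallauer {\cite[Part~II]{BG25a}}]\label{thm:BG}
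Let $G$ be finite and let $\kappa$ have characteristic $p$.
\begin{enumerate}
\item Each point of $\Spc(\Pm(G;\kappa))$ comes, along $\Psi^N\circ\mathrm{Res}_{G'}$, from some $p$-subgroups $N\trianglelefteq G'\leq G$ with $G'/N$ elementary abelian.
\item If $G$ is an elementary abelian $p$-group, the comparison map from $\Spc(\Pm(G;\kappa))$ to $\Spec^h(H^{\bullet\bullet}(G;\kappa))$ is injective.
\end{enumerate}
\end{theorem}

For a graded $L$-algebra $B$, let $\cA(G;B)$ be the analogous category of graded permutation modules. The following is a graded version of the fibrewise description given for Noetherian coefficients in \cite{DG,GM}.

\begin{lemma}\label{lem:fibres}
For $G$ profinite, the fibre of $\Spc(\cA(G;L))$ over $\p\in\Spec^h(L)$ is homeomorphic to $\Spc(\Pm(G;\kappa(\p)))$, compatibly with restriction and inflation.
\end{lemma}
\begin{proof}
Let $\kappa^\bullet$ be the graded residue field of $\p$. The category $\Pm(G;\kappa(\p))$ is a full tt-subcategory of $\cA(G;\kappa^\bullet)$, and every object of the latter is a sum of twists of objects of the former. So they have the same spectrum.

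We may replace $L$ by its homogeneous localisation at $\p$. Then $\kappa^\bullet=\colim L/I$, over the finitely generated homogeneous ideals $I\subseteq\p$. Each $L/I$ is a perfect $L$-module. By (T2) and the graded Hopkins--Neeman theorem \cite{DS14}, the image of $\Spc(\cA(G;L/I))$ is the preimage of $\Spec^h(L/I)$. By (T4), $\Spc(\cA(G;\kappa^\bullet))$ surjects onto the fibre.

To see that this map is an embedding, we show that every support is pulled back from $\cA(G;L)$. An object $X\in\cA(G;\kappa^\bullet)$ comes from some $X_I\in\cA(G;L/I)$, which is compact over $L$. Let $\Lambda$ be the derived tensor product $L/I\otimes_L\kappa^\bullet$. It has finite-dimensional homotopy, with $\pi_0\Lambda=\kappa^\bullet$. Hence
\[X'\coloneqq X_I\otimes_L\kappa^\bullet=X_I\otimes_{L/I}\Lambda\]
is a finite extension of shifted twists of $X$. Conversely, $X=X'\otimes_\Lambda\kappa^\bullet$ lies in the localising ideal generated by $X'$. So $X$ and $X'$ have the same support.
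\end{proof}

\subsection{Polynomial coefficient rings}
We shall need the next lemma for rings which are not Noetherian. Part (1) follows arguments of Balmer \cite{Bal10} and Lau \cite{Lau}. Part (2) uses residue objects as in Mathew \cite{Mat} and Dell'Ambrogio--Stanley \cite{DSt}.

\begin{lemma}\label{lem:poly}
Let $B$ be a commutative $R$-algebra such that $S=\pi_{*,*}B$ is a polynomial ring over $\Z_p$ or $\F_p$ on countably many homogeneous generators. Let $\cK_B$ be the thick subcategory of $B$-modules generated by the twists of $B$, and let $\varrho:\Spc(\cK_B)\to\Spec^h(S)$ be the bigraded comparison map.
\begin{enumerate}
\item The map $\varrho$ is surjective. If $\varrho(\cQ)\subseteq\fP$, then $\cQ$ specialises to a point over $\fP$.
\item If $\pi_{i,*}B=0$ for odd $i$, then $\varrho$ is a homeomorphism, and it identifies $\supp(X)$ with the support of the $S$-module $\pi_{*,*}X$.
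\end{enumerate}
\end{lemma}
\begin{proof}
Localise at a homogeneous prime $\fP$. Since $S$ is coherent, every compact object has finitely presented homotopy. By Nakayama's lemma,
\begin{equation}\label{eq:nak}
X\neq0\ \Longrightarrow\ X\otimes\cone(y)\neq0\quad\text{for all homogeneous }y\in\fP.
\end{equation}
Let $\cP$ be a closed point. If $\cone(y)\in\cP$, then by compactness there is an $X\notin\cP$ with $X\otimes\cone(y)=0$, so $y\notin\fP$. Thus every closed point lies over $\fP$. The localised category is nonzero and every point specialises to a closed point, which proves (1).

For (2), note that the maximal ideal of $S_\fP$ is generated by a finite or countable homogeneous regular sequence $y_1,y_2,\dots$. Indeed, a regular system of parameters for the subring on $n$ variables extends to one for the subring on $n+1$ variables. Put
\[K_n=\cone(y_1)\otimes\dots\otimes\cone(y_n),\qquad K=\colim K_n.\]
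Then $\pi_{*,*}K$ is the graded residue field.

The homotopy of $\cone(y_n)$ is even and its top cell is odd, so an endomorphism of even degree is determined on the bottom cell. Hence $y_n$ acts by zero on $\cone(y_n)$, and so on $K$. This has two consequences.

First, every homotopy class of $K\otimes X$ extends successively over the $K_n$, and hence over $K$. Choosing a basis over the residue field, we see that $K\otimes X$ is a sum of shifted twists of $K$.

Second, $K_n\to K_n\otimes K_n$ is a split monomorphism. Suppose that $K\otimes X=0$ for a compact $X$, possibly in a finite localisation. Then $X\to K_n\otimes X$ is zero for some $n$, and therefore $K_n\otimes X=0$.

Now let $\cP$ lie over $\fP$, and suppose that $0\neq X\in\cP$. By \eqref{eq:nak} and the second consequence, $K\otimes X\neq0$. By the first, $K$ vanishes in the finite localisation killing $\cP$. By the second, some $K_n$ lies in $\cP$. This is impossible, since no $\cone(y_i)$ does. So, before localising, the only prime over $\fP$ is $\{X\mid(\pi_{*,*}X)_\fP=0\}$. This proves (2).
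\end{proof}

\section{The points of the spectrum}
In this section we find all the points of $\Spc(\cK(k))$. Until Section~\ref{sec:rational} we fix a prime $p\neq e$. We construct an object $C$ and divide the points of characteristic $p$ into three pieces:
\[\supp(C),\qquad\supp(\cone(p)\otimes\cone(\rho))\setminus\supp(C),\qquad\supp(\cone(p))\cap U(\cone(\rho)).\]
They are detected by $t$, by base change to $k^s$, and by real realisation, respectively.

Call $k$ \emph{$p$-finite} if $d\coloneqq\cd_pk(\sqrt{-1})$ is finite. Finitely generated fields are $p$-finite, and so are finite extensions of $p$-finite fields.

\subsection{The Bott map}
Bott self-maps are studied in general in \cite{BEO}. The case we need admits a short direct construction. Let $k_0$ be the prime field of $k$, let $k'=k\otimes_{k_0}k_0(\mu_p)$, and put
\[D=M(k')\otimes\cone(p)\otimes\cone(\rho).\]
The degree of $k'$ is prime to $p$, so $D$ has the same support as $\cone(p)\otimes\cone(\rho)$.

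\begin{lemma}\label{lem:bott}
There is a morphism $\tau:D\to D(1)$, defined over $k_0$, which induces multiplication by $\tau\in H^{0,1}(k';\F_p)$ on $H\otimes D$.
\end{lemma}
\begin{proof}
We construct the morphism over $k_0(\mu_p)$ and push it forward. Write
\[\unit\xrightarrow{\ \iota\ }\cone(p)\xrightarrow{\ \partial\ }\unit[1].\]
A primitive root of unity $\zeta:\unit\to\unit(1)[1]$ is killed by $p$. So $\zeta=\partial\tau_0$ for some $\tau_0:\unit\to\cone(p)(1)$, and $\tau_0$ lifts the class $\tau$. We must extend $\tau_0\otimes\id_{\cone(\rho)}$ along $\iota$. This is possible if it is killed by $p$.

For odd $p$, the identity of the Moore spectrum is killed by $p$. For $p=2$, twice the identity is $\iota\eta\partial$, where $\eta\in\pi_{1,0}R$ is the topological Hopf map. So $2\tau_0=\iota\eta\rho$. As $2\eta=0$, (R2) gives $\eta\in\{0,x_1\rho\}$. The claim follows because $\rho^2$ acts by zero on $\cone(\rho)$.

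After tensoring with $H$, two extensions differ by a morphism $\cone(\rho)[1]\to H/p\otimes\cone(\rho)(1)$. The cells of $\cone(\rho)$ are $\unit$ and $\unit(-1)$, and mod $p$ motivic cohomology vanishes in degree $-1$. So the extension becomes unique, and it is multiplication by $\tau$.
\end{proof}

Put $C=\cone(\tau:D\to D(1))$.

\begin{lemma}\label{lem:bounded}
\leavevmode
\begin{enumerate}
\item The support of $t(C)$ is the set of points of characteristic $p$.
\item If $k$ is $p$-finite, then $C$ is bounded for the $t$-structure.
\item If $k$ is $p$-finite and $X\in\cK(k)$, then $\pi_{i,*}(D\otimes X)=0$ for $i\ll0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $\rho$ has Chow degree $1$, so $t(\rho)=0$ and $\supp(t(D))=\supp(\cone(p))$. Since $t(D)$ is a bounded complex, the iterate $t(\tau^s):t(D)\to t(D)\{s\}[-2s]$ vanishes for large $s$. So $t(\tau)$ is not invertible at any point of $\supp(t(D))$. This gives (1).

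Let $E/k$ be finite separable. The kernel and cokernel of $\rho$ on $K^M_*(E)/p$ vanish in degrees above $d$. If $p$ is odd or $\sqrt{-1}\in E$, this holds because $\cd_pE\leq d$. Otherwise it follows from the long exact cohomology sequence of $E(\sqrt{-1})/E$.

By Lemma~\ref{lem:bott}, the Chow degrees of $\pi_{*,*}(H\otimes M(E)\otimes C)$ are therefore bounded independently of $E$. For the same reason, $\pi_{i,*}(H\otimes M(E)\otimes D)=0$ for $i\ll0$. Lemma~\ref{lem:devissage} now gives (2), and gives (3) for the generators of $\cK(k)$. The objects satisfying (3) form a thick subcategory.
\end{proof}

\subsection{The closed piece}
Suppose that $k$ is $p$-finite. By Lemma~\ref{lem:bounded}(2), $C$ is a finite extension of shifted objects of the heart of the $t$-structure. It thus lies in the thick tensor ideal generated by $R_0$. By Lemmas~\ref{lem:descent} and \ref{lem:bounded}(1), the map $\varphi\coloneqq\Spc(t)$ sends the points of characteristic $p$ onto $\supp(C)$. To prove that it is injective, we need enough objects of $\cK(k)$.

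\begin{lemma}\label{lem:lift}
Let $k$ be $p$-finite, and let $G$ be a finite elementary abelian $p$-quotient of $\Gamma_k$. Let $z\in L/p\otimes H^{\bullet\bullet}(G;\F_p)$ be homogeneous. Then there is a $Y\in\cK(k)$ such that $t(Y)$ and $\cone(z)$ have the same support in each fibre of $\Spc(\cA(k))$ of characteristic $p$.
\end{lemma}
\begin{proof}
We may replace $z$ by a power at any stage.

\emph{The twist lifts.} Let $E$ be the cyclic extension fixed by a subgroup $N\leq G$ of index $p$. The augmentation $M(E)\to\unit$ extends over the cone of $1-\sigma$. Let $T_N$ be the cone of this extension. Its weight complex is \eqref{eq:sphere} tensored with $L$. Since $t$ is conservative, $T_N$ is invertible. Rationally, $T_N\simeq\unit[2]$.

After passing to $z^4$, we may regard $z$ as a morphism $\unit\to t(T)/p$, where $T$ is the tensor square of a shifted and twisted product of the $T_N$. The symmetry of $T\otimes T$ is the identity. Hence, for any commutative algebra $B$, the ring $\bigoplus_q\Hom(\unit,B\otimes T^{\otimes q})$ is commutative.

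\emph{A power of $z$ is integral.} Let $|G|=p^r$. The Bockstein of $\Z/p^{n+1}\to\Z/p^n$ is a derivation with values in $\F_p$-vector spaces. So $z^{p^r}$ lifts to $\Z/p^{r+1}$-coefficients in $\cA(G;L)$, and its integral Bockstein is $p^r$ times a torsion class. A torsion class restricts to zero on the trivial group, because $L$ is torsion free, and so it is killed by $|G|$. We may thus assume that $z$ comes from a morphism $\unit\to R_0\otimes T$, which we also call $z$.

\emph{For each $m$, a power of $z$ lifts to $R_m$.} Suppose that $y:\unit\to R_{m-1}\otimes T^{\otimes q}$ lifts $z^q$. The object $R_m$ is the fibre of a derivation $\delta:R_{m-1}\to\Pi[m+1]$, with $\Pi$ in the heart of the $t$-structure.

We claim that $\delta y$ is torsion. Rationally, $T^{\otimes q}\simeq\unit\{n\}[j]$ for some $n$ and $j$. If $j\neq-m-1$, the group containing $\delta y$ vanishes rationally. If $j=-m-1$, the group containing $y$ does. This proves the claim. For a suitable $s$ we then have $\delta(y^s)=sy^{s-1}\delta y=0$, and $y^s$ lifts to $R_m$.

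\emph{A power of $z$ acts on $C$.} The object $C\otimes R_{>0}$ is the fibre of $C\to C\otimes R_0$, so it is bounded above. The connectivity of $C\otimes R_{>m}$ tends to infinity with $m$. Choose $m$ such that $C\otimes R_{>m}\to C\otimes R_{>0}$ is zero, and choose $q$ such that $z^q$ lifts to $R_m$. The composite
\[C\xrightarrow{\ \id\otimes z^q\ }C\otimes R_0\otimes T^{\otimes q}\longrightarrow C\otimes R_{>0}[1]\otimes T^{\otimes q}\]
factors through the map from $C\otimes R_{>m}[1]\otimes T^{\otimes q}$, and so vanishes. Hence there is a morphism $\tilde z:C\to C\otimes T^{\otimes q}$ with $t(\tilde z)=\id\otimes z^q$.

Put $Y=\cone(\tilde z)$. Then $t(Y)\simeq t(C)\otimes\cone(z^q)$, and we conclude by Lemma~\ref{lem:bounded}(1).
\end{proof}

\begin{prop}\label{prop:closed}
For every field $k$, the map $\varphi$ restricts to a homeomorphism from the characteristic $p$ part of $\Spc(\cA(k))$ onto $V_p\coloneqq\supp(C)$.
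\end{prop}
\begin{proof}
By (T4) we may assume that $k$ is $p$-finite. By Lemma~\ref{lem:descent} it remains to prove injectivity. The space $\Spc(\cA(k))$ is the limit of the spaces $\Spc(\cA(G;L))$ over the finite quotients $G$ of $\Gamma_k$. It therefore suffices to prove the following statement, which we do for all $p$-finite fields at once, by induction on $|G|$:
\begin{quote}
if $v,w\in\Spc(\cA(k))$ have characteristic $p$ and $\varphi(v)=\varphi(w)$, then their images $\bar v,\bar w\in\Spc(\cA(G;L))$ agree.
\end{quote}

Suppose first that $\varphi(v)\in\supp(M(E))$, where $E$ is the fixed field of a proper subgroup $G'<G$. By (T2), $v$ and $w$ lift to points $v',w'$ of $\Spc(\cA(E))$. By the inductive hypothesis for $\Gamma_E\to G'$, there is a well-defined function
\[\lambda:\supp(C_E)\longrightarrow\Spc(\cA(G;L))\]
which sends $\varphi(u)$ to the image of $u$.

The algebra $E\otimes_kE$ is a product of $p$-finite fields. So every point of $\supp(C_{E\otimes_kE})$ has the form $\varphi(u)$, and $\lambda$ sends both of its projections to the image of $u$. By (T3), $\lambda$ is constant on the fibres of $\supp(C_E)\to\supp(C)$. Hence $\bar v=\lambda(\varphi(v'))=\lambda(\varphi(w'))=\bar w$.

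Otherwise, neither $\bar v$ nor $\bar w$ lies in the support of $L[G/G']$ for any proper subgroup $G'$. Both lie over $\p=\varpi(\varphi(v))$, so by Lemma~\ref{lem:fibres} they are points of $\Spc(\Pm(G;\kappa(\p)))$. In Theorem~\ref{thm:BG}(1) we must have $G'=G$ for both points. Thus $G$ is a $p$-group, and both points lie in the image of $\Spc(\Psi^\Phi)$, where $\Phi$ is the Frattini subgroup.

Assume that $\bar v\neq\bar w$. Since $\Psi^\Phi$ is a retraction of inflation, their images in $\Spc(\Pm(G/\Phi;\kappa(\p)))$ differ. By Theorem~\ref{thm:BG}(2), some homogeneous $z\in H^{\bullet\bullet}(G/\Phi;\kappa(\p))$ is invertible at exactly one of them. After clearing denominators, $z$ comes from $L/p\otimes H^{\bullet\bullet}(G/\Phi;\F_p)$. The object $Y$ of Lemma~\ref{lem:lift} then lies in exactly one of $\varphi(v)$ and $\varphi(w)$, a contradiction.
\end{proof}

\subsection{The \'etale piece}
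Put $W_p=\supp(D)\setminus\supp(C)$.

\begin{lemma}\label{lem:etale}
Every point of $W_p$ comes from $\Spc(\cK(k^s))$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:image}, we must show that a prime containing $C$ and some $M(E)$ contains $D$. By continuity we may assume that $k$ is $p$-finite. Let $g:\unit\to J$ be the map to the cone of $M(E)\to\unit$, and put $n=d+2$. Modulo the prime, both $\tau$ and $g$ are invertible. So it is enough to prove that
\[\tau^s\otimes g^{\otimes n}:D\longrightarrow D(s)\otimes J^{\otimes n}\]
vanishes for large $s$. We show that $\pi_{0,0}Y=0$, where $Y=D^\vee\otimes D[\tau^{-1}]\otimes J^{\otimes n}$.

By \eqref{eq:BL}, $\pi_{i,j}(H\otimes Y)$ is the Galois cohomology of $k'$ in degree $-i$ with coefficients in
\[\cone(\rho)_{\et}\otimes D^\vee_{\et}\otimes J_{\et}^{\otimes n}.\]
The complex $J_{\et}$ is concentrated in cohomological degree $-1$, and $D^\vee_{\et}$ in degrees $0$ and $1$. The complex $\cone(\rho)_{\et}$ is a module $Q$ in degree $0$.

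For every module $Q'$, the cohomology of $Q\otimes Q'$ vanishes above degree $d$. Indeed, either $\cd_pk\leq d$, or $p=2$ and $Q$ is induced from $k(\sqrt{-1})$. Hence $\pi_{i,*}(H\otimes Y)=0$ for $-i>d+1-n$, that is, for $i\leq0$. By Lemma~\ref{lem:bounded}(3) we may apply Lemma~\ref{lem:devissage} to $Y$, and $\pi_{0,0}Y=0$.
\end{proof}

Let $\widehat R$ be the $p$-completion of $R$ over $k^s$. Modulo each power of $p$, the slice spectral sequence is concentrated in even degrees and collapses. Hence
\[S\coloneqq\pi_{*,*}\widehat R=(L\otimes\Z_p)[\tau],\qquad\tau\in\pi_{0,-1}\widehat R.\]
Every bihomogeneous element has the form $\ell\tau^j$ with $\ell\in L\otimes\Z_p$ homogeneous. So the bihomogeneous primes of $S$ are $\p S$ and $\p S+(\tau)$, for $\p\in\Spec^h(L\otimes\Z_p)$. By Lemma~\ref{lem:poly}(2), base change to $\widehat R$ gives a continuous map
\[\psi:\Spec^h(S)\longrightarrow\Spc(\cK(k)).\]
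For $\p\ni p$ we define $\et(\p)=\psi(\p S)$.

\begin{prop}\label{prop:etale}
Let $\p$ have characteristic $p$. Then $\et(\p)$ is the unique point of $W_p$ over $\p$, and $\psi(\p S+(\tau))=a(\p)$. These are the only points over $\p$ which come from $k^s$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:etale} we may assume that $k=k^s$. Since $\widehat R\otimes\cone(p)\simeq\cone(p)$, (T1) shows that every point of characteristic $p$ is in the image of $\psi$. So there are at most two points over $\p$.

The module $\pi_{*,*}C$ has bounded Chow degree and $\tau$ has Chow degree $2$. Hence $\et(\p)\notin\supp(C)$. The class $\rho$ maps to zero in $S$, because its degree is odd. Hence $\et(\p)\in\supp(D)$. The other point over $\p$ must be $a(\p)\in\supp(C)$.
\end{proof}

\subsection{The open of $\cone(\rho)$}
Put $U=U(\cone(\rho))$. Since $2\rho=0$, its points have characteristic $2$.

\begin{prop}\label{prop:real}
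There is a homeomorphism $U\cong\Sper(k)\times\Spec^h(L/I_\infty)$ over $\Spec^h(L)$, compatible with base change. The point $r_\alpha(\p)$ lies in $\supp(X)$ if and only if $\p$ lies in the support of $\pi_*\mathrm{Re}_\alpha(X)$.
\end{prop}
\begin{proof}
By Bachmann's theorem \cite{Bac}, $\SH(k)[\rho^{-1}]$ is the category of sheaves of spectra on $\Sper(k)$, naturally in $k$. Over $\Q$ the equivalence is real Betti realisation. We may assume that $\Sper(k)$ is nonempty. Then $R$ corresponds to the constant sheaf $\MO$, and $\mathrm{Re}_\alpha$ is the stalk at $\alpha$. The map $L\to\pi_*\MO$ classifies the formal group law of $\MO$, so it is surjective with kernel $I_\infty$ \cite{Qui}.

Sheaves of spectra on a Boolean space are compactly generated by the unit \cite[Section~4.2]{SS}. So the idempotent completion of $\cK(k)/\langle\cone(\rho)\rangle$ is the colimit of the categories $(\Mod_\MO^\omega)^\Sigma$, over the finite quotients $\Sigma$ of $\Sper(k)$. By (T4), it remains to identify $\Spc(\Mod^\omega_\MO)$ with $\Spec^h(\pi_*\MO)$, with supports given by homotopy.

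The ring $\pi_*\MO$ is polynomial over $\F_2$. By the Hopkins--Mahowald theorem \cite[Section~4]{MNN}, there is an $\mathbb{E}_2$-map $\mathrm{H}\F_2\to\MO$. Each polynomial generator gives a map to $\MO$ from the free $\mathbb{E}_1$-ring on a sphere. The product of all these maps is an equivalence of $\mathbb{E}_1$-rings from the dg algebra $(\pi_*\MO,0)$ to $\MO$.

Let $X,Y$ be perfect dg modules over a graded polynomial algebra in finitely many variables, with zero differential. Then $X$ lies in the thick subcategory generated by $Y$ if and only if the support of $\pi_*X$ is contained in that of $\pi_*Y$ \cite[Sections~6 and~8]{BIK}. Any two perfect modules over $(\pi_*\MO,0)$ are defined using finitely many variables, so the same holds for $\MO$.

Therefore $X$ generates the same thick subcategory as $\cone(y_1)\otimes\dots\otimes\cone(y_n)$, whenever the $y_i$ cut out the support of $\pi_*X$. It follows that $\supp(X)$ is the preimage of that support under the comparison map, which is thus an embedding. It is surjective because $\pi_*\MO$ is coherent \cite[Theorem~7.3]{Bal10}.
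\end{proof}

\subsection{The rational piece}\label{sec:rational}
Here all modules are over $R_\Q$, and they need not be Artin--Tate. Following Kimura \cite{Kim}, call a compact module \emph{odd} if one of its symmetric powers vanishes, and \emph{even} if one of its exterior powers does. Suspension exchanges the two classes. Even objects are closed under tensor products \cite{Kim}, and odd objects under extensions \cite{Gul}. A morphism $F\to\unit$ with $F$ odd is $\otimes$-nilpotent, because its $n^{th}$ power factors through $\mathrm{Sym}^nF$.

Call $\unit\to P$ \emph{mild} if its fibre is a sequential colimit of finite extensions of sums of odd objects. A morphism from a compact object to such a fibre factors through a finite extension of odd objects. Let $f:\unit\to X$ be a morphism with $X$ compact. Applying this observation to the dual of $f$, we find:
\begin{equation}\label{eq:mild}
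\text{if $P$ is mild and $\unit\xrightarrow{f}X\to X\otimes P$ is zero, then $f$ is $\otimes$-nilpotent.}
\end{equation}
The inductive step below is a relative of Voevodsky's nilpotence theorem for cycles algebraically equivalent to zero \cite{Voe95}.

\begin{prop}\label{prop:rational}
If $\p$ has characteristic zero, then $a(\p)$ is the only point of $\Spc(\cK(k))$ over $\p$.
\end{prop}
\begin{proof}
By (T1) and Lemma~\ref{lem:fibres}, it suffices to show that $t$ detects $\otimes$-nilpotence rationally. Base change along an algebraic extension is rationally faithful, so we may assume that $k$ is algebraically closed.

Let $f:\unit\to X$ satisfy $t(f)=0$, and choose a weight decomposition $X_{<0}\to X\to X_{\geq0}$. The map $\Hom(\unit,X_{\geq0})\to\Hom(\unit,R_0\otimes X_{\geq0})$ is bijective, so $f$ factors through $X_{<0}$. It is therefore enough to prove the following claim:
\begin{quote}
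if $X$ is a finite extension of objects $\unit\{n\}[i]$ with $i<0$, then every $f:\unit\to X$ is $\otimes$-nilpotent.
\end{quote}
By continuity we may assume that $k$ has finite transcendence degree over its prime field. We argue by induction on this degree.

In degree zero, the theorems of Borel and Quillen show that $H^{i,n}(k;\Q)=0$ for $n>0$ and $i\neq1$. We construct rational Tate motives $\Q=P_0\to P_1\to\cdots$ such that $P_n/P_{n-1}$ is a sum of copies of $\Q(-n)$. Given $P_{n-1}$, the group $\Hom(\Q(-n),P_{n-1}[i])$ vanishes for $i\neq1$. Let $P_n$ be the cone of the morphism $\bigoplus\Q(-n)[-1]\to P_{n-1}$ given by a basis for $i=1$. The colimit $P_\infty$ has $\pi_{*,*}P_\infty=\Q$, in bidegree $(0,0)$.

The module $P=R\wedge P_\infty$ is mild, and $H\otimes P\simeq P_\infty$. By Lemma~\ref{lem:devissage}, $\pi_{*,*}P$ is concentrated in Chow degree zero. Hence $\pi_{0,0}(X\otimes P)=0$, and \eqref{eq:mild} applies.

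Now let $k$ have transcendence degree one over an algebraically closed field $F$ for which the claim holds. Spread out $X$, its cells and $f$ over a smooth connected affine curve $Y/F$, and choose $y\in Y(F)$. By induction the fibre $f_y$ is $\otimes$-nilpotent. Replacing $f$ by a power, we may assume that $f_y=0$.

After base change, the curve $\pi:Y_k\to\Spec(k)$ has two rational points: $y$, and a point $\xi$ at which the fibre of $f$ is the original morphism. They give two augmentations of the commutative algebra $B=\pi_*\unit$. For either point $z$, the natural map $\pi_*X\otimes_{B,z}\unit\to X_z$ is an equivalence, since this is so for twists of the unit. Put $P=\unit\otimes_{\xi,B,y}\unit$. Then
\[f_\xi\otimes P\simeq\pi_*f\otimes_BP\simeq f_y\otimes P=0.\]

It remains to see that $P$ is mild. The cone $h$ of $\unit\to B$ is built from the $h^1$ of the smooth compactification of $Y_k$ and from copies of $\unit(-1)[-1]$. So $h$ is odd \cite{Kim}. The skeletal filtration of the bar construction $P$ has quotients $(h[1])^{\otimes j}$, which are even. The fibre of $\unit\to P$ is therefore filtered by the odd objects $(h[1])^{\otimes j}[-1]$ with $j\geq1$. By \eqref{eq:mild}, $f_\xi$ is $\otimes$-nilpotent.
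\end{proof}

\section{The topology}
Propositions~\ref{prop:closed}, \ref{prop:etale}, \ref{prop:real} and \ref{prop:rational} give the decomposition of Theorem~A as a set, and they show that $\varphi$ is injective. We now compute the specialisations which leave one of the pieces. As in \cite{SS}, they come from the separable and real closures of $k$.

\begin{prop}\label{prop:spec-etale}
Statements \textup{(1)} and \textup{(2)} of Theorem~B hold.
\end{prop}
\begin{proof}
The points $a(\p)$ and $\et(\p)$ come from $k^s$. By Lemma~\ref{lem:image}, so do their specialisations. By Propositions~\ref{prop:etale} and \ref{prop:rational}, these are among the points listed.

Conversely, $a(\p)\rightsquigarrow a(\q)$ because $\Spc(\cA(k^s))=\Spec^h(L)$ \cite{DS14}. If $p\in\p\subseteq\q$, apply $\psi$ to the chain $\p S\subseteq\q S\subseteq\q S+(\tau)$. This gives $\et(\p)\rightsquigarrow\et(\q)\rightsquigarrow a(\q)$.

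Finally, let $\p$ have characteristic zero and let $\q\supseteq\p$ have characteristic $p$. The map $L\to L\otimes\Z_p$ is flat, so there is a homogeneous prime $\p'$ over $\p$ contained in $\q(L\otimes\Z_p)$. Then $\psi(\p'S)\rightsquigarrow\et(\q)$, and $\psi(\p'S)=a(\p)$ by Proposition~\ref{prop:rational}.
\end{proof}

\begin{prop}\label{prop:spec-real}
Statement \textup{(3)} of Theorem~B holds.
\end{prop}
\begin{proof}
The listed points are exactly those which come from $k_\alpha$ and lie over a prime containing $\p$. They form a closed set by Lemma~\ref{lem:image}. We know that $r_\alpha(\p)\rightsquigarrow r_\alpha(\q)$, and that $b_\alpha(\q)$ specialises to $a_\alpha(\q)$ and $a(\q)$. So we may assume that $k$ is real closed, and we must show that $r_\alpha(\p)$ specialises to $\et(\p)$ and to $b_\alpha(\p)$.

Let $\nu:\Spec(k^s)\to\Spec(k)$, and consider the motivic $\mathbb{E}_\infty$-ring
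\[H'=(\nu_*\nu^*\mathrm{H}\F_2)^{hC_2}.\]
The mod $2$ motivic cohomology of $k^s$ is $\F_2[\tau]$, in cohomological degree zero. Hence
\[\pi_{*,*}H'=H^*(C_2;\F_2[\tau])=\F_2[\theta,\tau],\qquad\theta\in\pi_{-1,0}H',\]
and $\rho=\theta\tau$ by Kummer theory. The extension $\F_2\to\F_2[C_2]\to\F_2$ identifies $H'\wedge\Spec(k^s)_+$ with $\cone(\theta)$.

Put $B=H'\wedge R$. Then $B\otimes-$ maps $\cK(k)$ to $\cK_B$, and it sends $M(k^s)$ to $\cone(\theta)$. Since $H'$ is oriented,
\[\pi_{*,*}B=\F_2[\theta,\tau][b_1,b_2,\dots].\]
The ring $L$ acts through the mod $2$ Hurewicz map to $\F_2[b_1,b_2,\dots]$. This map has kernel $I_\infty$, and its target is a polynomial algebra over its image \cite{Qui}. So $\p$ generates a prime $\fP\subseteq\pi_{*,*}B$ over $\p$.

By Lemma~\ref{lem:poly}(1), there are points $\cQ_0,\dots,\cQ_3$ of $\Spc(\cK_B)$ over the primes
\[\fP,\qquad\fP+(\tau),\qquad\fP+(\theta),\qquad\fP+(\theta,\tau),\]
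with $\cQ_0\rightsquigarrow\cQ_1\rightsquigarrow\cQ_3$ and $\cQ_0\rightsquigarrow\cQ_2$. Their images in $\Spc(\cK(k))$ lie over $\p$, and we identify them in turn.

At $\cQ_0$ the class $\rho$ is invertible, so its image is $r_\alpha(\p)$.

The points $\cQ_2$ and $\cQ_3$ lie in the support of the algebra $B\otimes M(k^s)$. By (T2) they lift to its category of modules, that is, to modules over $\mathrm{H}\F_2\wedge R$ over $k^s$. This ring is $2$-complete, so it receives a map from $\widehat R$. The map sends $\tau$ to $\tau$, as one sees by composing with the multiplication $\mathrm{H}\F_2\wedge R\to\mathrm{H}\F_2$. By Proposition~\ref{prop:etale}, the images of $\cQ_2$ and $\cQ_3$ are $\et(\p)$ and $a(\p)$.

The image of $\cQ_1$ contains $M(k^s)$ and does not contain $\cone(\rho)$. So it is $a_\alpha(\p)$ or $b_\alpha(\p)$. It specialises to $a(\p)$, whereas $a_\alpha(\p)$ is closed in its fibre by Proposition~\ref{prop:closed} and Lemma~\ref{lem:fibres}. Hence it is $b_\alpha(\p)$.
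\end{proof}

\begin{proof}[Proof of Theorems A and B]
We first check that $\varphi$ reflects specialisations. For those starting in positive characteristic, this is Proposition~\ref{prop:closed}. If $\p$ has characteristic zero, the specialisations of $a(\p)$ in $V$ are the $a(\q)$, and these already hold in $\Spc(\cA(k))$. By (T5), $\varphi$ is an embedding. Lemma~\ref{lem:fibres} describes the fibres of its image.

The map $\varpi:W_p\to\Spec^h(L/p)$ is a spectral bijection. It reflects specialisations by Proposition~\ref{prop:spec-etale}, so it is a homeomorphism. With Proposition~\ref{prop:real}, this proves Theorem~A.

The set $V_p=\supp(C)$ is closed, and the other closures were found in Propositions~\ref{prop:spec-etale} and \ref{prop:spec-real}. The conditions on $Z$ in Theorem~B are clearly necessary. Suppose that they hold, and let $\cP$ lie in the closure of $Z$ for the constructible topology. If $\cP$ has positive characteristic, it lies in one of the constructible sets $V_p$, $W_p$ or $U$. Since $Z$ meets that set in a relatively closed subset, $\cP\in Z$. If $\cP$ has characteristic zero, then $\varpi(\cP)\in\varpi(Z)$, and $\cP\in Z$ by Proposition~\ref{prop:rational}. So $Z$ is proconstructible, and it is closed by (T5).
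\end{proof}

\begin{proof}[Proof of Corollary C]
The three conditions say that $\supp(X)\subseteq\supp(Y)$ on $V$, on each $W_p$, and on $U$, respectively. This follows from Theorem~A, Lemma~\ref{lem:poly}(2) and Proposition~\ref{prop:real}.
\end{proof}

\section{Remarks on related spectra}
\begin{remark}
Voevodsky motives with $\F_p$-coefficients only see the fibre over the maximal ideal $\mathfrak m=(p,x_1,x_2,\dots)$. By Theorem~A, this fibre has the same Artin and \'etale points as the space of \cite[Theorem~D]{SS}. At $p=2$, however, that space has two points for each ordering $\alpha$ at which $\rho$ is invertible. Both are sent to the single point $r_\alpha(\mathfrak m)$. Thus the support of the motive $\cone(\tau)$ over a formally real field is not the preimage of the support of any Artin--Tate cobordism motive. This is why $\cone(\rho)$ has to appear in Lemma~\ref{lem:bott}.
\end{remark}

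\begin{remark}
The subspace $V$ depends only on $\Gamma_k$ and $e$. By (T4) it is the limit of the spaces $\Spc(\cA(G;L'))$, over the finite quotients $G$ of $\Gamma_k$ and the subrings $L'=\Z[1/e][x_1,\dots,x_n]$. Forgetting the grading is faithful. By \cite{San}, each of these spaces is therefore a spectral quotient of the spectrum of permutation $L'G$-modules, which is described in \cite{DG,GM}.
\end{remark}

\end{document}
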